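\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\G}{\mathbf G}
\renewcommand{\P}{\mathbf P}
\renewcommand{\L}{\mathbf L}
\renewcommand{\H}{\mathbf H}
\newcommand{\N}{\mathbf N}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\ga}{\Gamma}
\newcommand{\bs}{\backslash}
\newcommand{\oX}{\overline X}
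\DeclareMathOperator{\SL}{\mathbf{SL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}

\begin{document}

\title[Higher Homotopy Groups]{The Higher Homotopy Groups of Reductive
Borel-Serre Compactifications and the Congruence Subgroup Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be an absolutely almost simple, simply connected group of rank $r$
over a number field $k$. Let $M_\ga$ be the reductive Borel-Serre
compactification attached to an $S$-arithmetic subgroup $\ga$. Ji, Murty,
Saper and Scherk computed $\pi_1(M_\ga)$ and found the congruence subgroup
kernel in the limit over all congruence subgroups. We determine the homotopy
type of $M_\ga$ for every $\ga$, and we extend the centrality of the
congruence subgroup kernel to higher homotopy groups: $\G(k)$ acts trivially
on the inverse system of the groups $\pi_i(M_\ga)$ for all $i<r$. The bound is
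sharp for $\SL_n(\Z)$. We deduce the ranks of these homotopy groups, and we
prove that mod $p$ completed cohomology is finite in degrees below $r$. The
analogous statement for Satake compactifications fails in degree two.
\end{abstract}
\maketitle

\section{Introduction}

The reductive Borel-Serre compactification of an arithmetic locally symmetric
space is obtained from the Borel-Serre compactification by collapsing the
nilmanifolds at infinity. Ji, Murty, Saper and Scherk \cite{JMSS} constructed
it for $S$-arithmetic groups $\ga$ and proved that its fundamental group is
$\ga/\ga_{fix}$, where $\ga_{fix}$ is generated by the stabilizers of points.
In higher rank this group is finite, and its limit over all congruence
subgroups is the congruence subgroup kernel (see also \cite{Scherk}). For neat
arithmetic groups, Jansen \cite{Jansen} went on to describe the whole
stratified homotopy type by a category of parabolic subgroups. Related models
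appear in \cite{ChenLooijenga} and \cite{ClausenJansen}.

This paper concerns the behavior of the higher homotopy groups as the level
varies. The main structural fact about the congruence subgroup kernel is that
it is central in higher rank \cite{Ra1,Ra2}. We show that this is the first
case of a theorem which holds in every degree below the $k$-rank.

The rest of this section gives precise statements. Section~2 contains
preliminaries on classifying spaces and Tits buildings. In section~3 we find
the homotopy type of the compactification, and in section~4 we set up the
towers of subgroups that we need. Section~5 states the main theorem and
derives its corollaries, and section~6 proves it. The Appendix shows that the
range cannot be enlarged in general and that Satake compactifications behave
differently.

\subsection{The tower of compactifications}

Let $k$ be a number field, $S$ a finite set of places containing the set
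$S_\infty$ of infinite places, and $\OO_S$ the ring of $S$-integers.
Throughout, $\G$ is a connected, absolutely almost simple, simply connected
$k$-group of $k$-rank $r\ge1$. Integral points are taken with respect to a
fixed embedding $\G\subset\mathbf{GL}_d$. Let $X_\infty$ be the symmetric space
of $\G(k\otimes\R)$ and let $X_u$ be its compact dual. Let $X_f$ be the product
of the Bruhat-Tits buildings at the finite places of $S$. Following
\cite{JMSS}, for an $S$-arithmetic subgroup $\ga\subset\G(k)$ we put
\[
\oX^{RBS}=\oX_\infty^{RBS}\times X_f,\qquad M_\ga=\ga\bs\oX^{RBS}.
\]
If $g\in\G(k)$ and $\ga'\subset g^{-1}\ga g$, translation by $g$ gives a map
\[
f_g\colon M_{\ga'}\longrightarrow M_\ga .
\]
Thus $\G(k)$ acts on the tower of all the $M_\ga$, and also on the tower of
those with $\ga$ an $S$-congruence subgroup. We take base points in the image
of the simply connected space $\oX^{RBS}$ and identify them along paths in that
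space. Then $f_g$ induces well-defined maps of homotopy groups.

\subsection{Homotopy groups}

Our first result (Theorem~\ref{thmType}) is that, for every $S$-arithmetic
$\ga$, the space $\oX^{RBS}$ is a classifying space for the family of finitely
generated virtually unipotent subgroups of $\ga$. This determines the homotopy
type of $M_\ga$ with no assumption of neatness and no restriction on $S$. On
fundamental groups it gives back the formula of \cite{JMSS}.

Our main result (Theorem~\ref{thmMain}) is the following. Suppose $r\ge2$.
\emph{For every $\ga$ and every $g\in\G(k)$ there is a subgroup $\ga'$ of finite
index in $\ga\cap g^{-1}\ga g$ such that the maps
$f_1,f_g\colon M_{\ga'}\to M_\ga$ are homotopic on the $(r-1)$-skeleton.}

To compare this with the congruence subgroup problem, define
\begin{equation}\label{eqnCi}
C_i(S,\G)=\varprojlim_{\ga\ S\text{-congruence}}\pi_i(M_\ga).
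\end{equation}
By \cite{JMSS}, $C_1(S,\G)$ is the congruence subgroup kernel. For $i<r$ we
obtain these consequences.
\begin{enumerate}
\item $\G(k)$ acts trivially on $C_i(S,\G)$, and indeed on the inverse system
which defines it (Corollary~\ref{corCentral}).
\item For $i\ge2$ and every $\ga$, the group $\pi_i(M_\ga)$ is finitely
generated, of the same rank as $\pi_i(X_u)$ (Corollary~\ref{corRational}).
\item For every prime $p$ and every tame level, the mod $p$ completed
cohomology of $\G$ in degree $i$ is finite, and $\G(k\otimes\Q_p)$ acts
trivially on it (Corollary~\ref{corCompleted}).
\end{enumerate}
For example, the dimension of $H^i(\SL_n(\Z,p^m);\F_p)$ is bounded
independently of $m$ whenever $i\le n-2$. For $i=n-1$ both this and (1) fail.

The closest earlier result that we know is due to Calegari and Emerton
\cite{CE}. They proved (3) for $\SL_n$ when $n$ is sufficiently large compared
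with $i$, by homological stability; see \cite{Calegari,RW} for the stable
groups. In degrees below the rational rank, Abert, Bergeron, Fr\k{a}czyk and
Gaboriau \cite{ABFG} used the Tits building to show that mod $p$ Betti numbers
grow sublinearly in the index. With complex coefficients, the cohomology of an
arithmetic group is known to be independent of the level below the real rank
\cite{LiSun,BaderSauer}. Those proofs are analytic and give no information on
torsion. Our proof is topological and allows arbitrary coefficients. It shares
with the work of Bader, Bader, Bader and Sauer on $L^p$-cohomology \cite{BBBS}
the idea of an induction over Levi subgroups by means of opposite parabolic
subgroups.

\begin{rem}
For $i=1$, centrality is known as soon as the $S$-rank
$\sum_{v\in S}\operatorname{rank}_{k_v}\G$ is at least two \cite{Ra2}. One would
like to have (1) for all $i$ below the $S$-rank. The two ranks agree for split
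groups over $\Z$ or over an imaginary quadratic ring of integers. When they
differ we do not prove the stronger statement; see \S\ref{ssectSrank}.
\end{rem}

\section{Classifying spaces and Tits buildings}

We write $E\ga$ for the subgroup of $\ga$ generated by its unipotent elements.
The following known results will be used freely.
\begin{itemize}
\item The action of $\ga$ on $\oX^{RBS}$ is discontinuous and
$\pi_1(M_\ga)=\ga/\ga_{fix}$. One has $E\ga\subset\ga_{fix}$, with equality if
$\ga$ is neat \cite{JMSS}.
\item If $r\ge2$, then $E\ga$ has finite index in $\ga$, and the congruence
subgroup kernel is finite and central \cite{Ra1,Ra2}.
\item Every proper normal subgroup of $\G(k)$ or of $\G(k_v)$ is central. This
follows from Tits' simplicity theorem \cite{Tits} and the solution of the
Kneser-Tits problem over local and global fields \cite{Gille}.
\end{itemize}
In particular, if $r\ge2$, the universal cover of $M_\ga$ is $M_{\ga_{fix}}$.
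Also every $\ga$ contains a neat $S$-arithmetic subgroup whose
compactification is simply connected.

\subsection{Families of subgroups}

Let $\mathfrak F$ be a family of subgroups of a group $H$, closed under
conjugation and passage to subgroups. A \emph{classifying space} for
$\mathfrak F$ is an $H$-CW complex whose isotropy groups lie in $\mathfrak F$
and in which each member of $\mathfrak F$ has a contractible fixed set. Any
$H$-CW complex with isotropy groups in $\mathfrak F$ maps to it, uniquely up to
$H$-homotopy. Its quotient by $H$ is homotopy equivalent to the nerve of the
category of the $H$-sets $H/U$, $U\in\mathfrak F$. See \cite{Lueck}.

Fix a classifying space $\E$ for the family of all unipotent subgroups of
$\G(k)$. We take it to be the realization of a simplicial set. It is also a
classifying space for the unipotent subgroups of any $H\subset\G(k)$.

\begin{lem}\label{lemFamilies}
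\begin{enumerate}
\item Let $H'=V\rtimes H\subset\G(k)$, where $V$ is unipotent. Then
$\E^V\subset\E$ is an $H'$-homotopy equivalence, and $H\bs\E\to H'\bs\E$ is a
homotopy equivalence.
\item Let $H\subset\G(k)$ act on a simplicial set $Y$. Suppose $Y$ is
equivariantly contractible for each finitely generated unipotent subgroup of
$H$. Then $H\bs(\E\times Y)\to H\bs\E$ is a homotopy equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
If $U\subset H'$ is unipotent, so is $UV$, and hence $(\E^V)^U=\E^{UV}$ is
contractible. Thus $\E^V$ is a classifying space for the unipotent subgroups of
both $H'$ and $H$. Since $H\bs\E^V=H'\bs\E^V$, (1) follows.

In (2), the fiber over a cell with stabilizer $U$ is $U\bs Y$. This is the
filtered colimit of the contractible simplicial sets $U_0\bs Y$, with
$U_0\subset U$ finitely generated, so it is contractible. Now use induction
over the skeleta of $\E$.
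\end{proof}

\subsection{Fixed sets in the Tits building}

Let $\L\subset\G$ be a connected reductive $k$-subgroup of semisimple $k$-rank
$s\ge1$. Its Tits building $\T$ is $(s-2)$-connected, by the Solomon-Tits
theorem. We write $\N_\P$ for the unipotent radical of a parabolic subgroup
$\P$. The next lemma is an instance of the convexity arguments in \cite{Serre}.

\begin{lem}\label{lemConvex}
Let $H\subset\L(k)$ have a nontrivial normal unipotent subgroup $U$. Then
$\T^H$ is contractible. So is the poset $\mathcal P(H,U)$ of parabolic
$k$-subgroups $\P$ of $\L$ with $H\subset\P(k)$ and $U\subset\N_\P(k)$.
\end{lem}

\begin{proof}
The theorem of Borel and Tits \cite{BT}, applied to the Zariski closure of $U$,
provides some $\P\in\mathcal P(H,U)$. Give $\T$ its spherical metric; this does
not change the homotopy types of subcomplexes. Choose $x$ in the open simplex
of $\P$. A parabolic subgroup opposite to $\P$ meets $\N_\P$ trivially, so no
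$y\in\T^H$ is antipodal to $x$. The geodesic from $x$ to $y$ is therefore unique
and is fixed by $H$. These geodesics contract $\T^H$.

Let $\T'\subset\T^H$ be the union of the open simplices of the members of
$\mathcal P(H,U)$. Its complement in $\T^H$ is a subcomplex, so $\T'$
deformation retracts onto the order complex of $\mathcal P(H,U)$. If $y\in\T'$,
choose an apartment containing $x$ and $y$. A root which is positive at $x$ and
at $y$ is positive on the geodesic between them. Hence $U$ lies in the
unipotent radical attached to each point of this geodesic, and the contraction
preserves $\T'$.
\end{proof}

\begin{lem}\label{lemFreeCells}
Let $c\T$ be the cone on $\T$ and let $H\subset\L(k)$. The pair
$(\E\times c\T,\E\times\T)$ is $H$-homotopy equivalent, relative to
$\E\times\T$, to a relative $H$-CW complex whose cells are all free and of
dimension at least $s$.
\end{lem}

\begin{proof}
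The space $\E\times\T$ is $(s-2)$-connected, so it can be made contractible by
attaching free $H$-cells of dimension at least $s$. By Lemma~\ref{lemConvex}
the result is a classifying space for the unipotent subgroups of $H$. So is
$\E\times c\T$.
\end{proof}

\section{The homotopy type of the compactification}

A group is \emph{virtually unipotent} if it has a unipotent subgroup of finite
index.

\begin{thm}\label{thmType}
For any $S$-arithmetic subgroup $\ga$, the space $\oX^{RBS}$ is $\ga$-homotopy
equivalent to a cocompact classifying space for the family $\mathfrak V$ of
finitely generated virtually unipotent subgroups of $\ga$. In particular,
$M_\ga$ is homotopy equivalent to a finite complex and to the nerve of the
category of the $\ga$-sets $\ga/H$, $H\in\mathfrak V$.
\end{thm}

\begin{proof}
Put $Y=\oX_\infty^{RBS}$. For a parabolic $k$-subgroup $\P$, possibly $\G$, let
$X_P$ be its stratum in $Y$ and let $Y_P$ be the closure of $X_P$. Let $\oX_P$
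be the Borel-Serre bordification of $X_P$. The closed faces $\overline{e(P)}$
of $\oX_\infty^{BS}$ form a locally finite family, and $\oX_P$ is the quotient
of $\overline{e(P)}$ by $\N_\P(k\otimes\R)$ \cite{BS}. Since $Y$ has the
quotient topology, it is built by attaching the spaces $\oX_P$, in order of
increasing rank, along the maps
\begin{equation}\label{eqnAttach}
\partial\oX_P\longrightarrow\partial Y_P=\bigcup_{\bQ\subsetneq\P}Y_Q
\end{equation}
(compare \cite{ClausenJansen}).

Let $\ga_0$ be an arithmetic subgroup. The group $\ga_0\cap\P(k)$ acts on the
manifold with corners $\oX_P$ through its quotient by $\ga_0\cap\N_\P(k)$, and
this quotient acts properly and cocompactly. Thus $(\oX_P,\partial\oX_P)$ is a
finite equivariant CW pair \cite{Illman,Ji}. There are finitely many
$\ga_0$-conjugacy classes of $\P$. So $Y$ has the $\ga_0$-homotopy type of a
finite $\ga_0$-CW complex whose isotropy groups are finitely generated and
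virtually unipotent. The group $\ga$ has finitely many orbits on the simplices
of the barycentric subdivision of $X_f$, and their stabilizers are arithmetic.
Hence $Y\times X_f$ has the $\ga$-homotopy type of a finite $\ga$-CW complex
with isotropy groups in $\mathfrak V$.

It remains to show that $Y^H\times X_f^H$ is weakly contractible for
$H\in\mathfrak V$. Let $U\subset H$ be a normal unipotent subgroup of finite
index. A finitely generated unipotent group is bounded at each finite place.
So $X_f^H$ is nonempty and convex, and $H$ lies in an arithmetic subgroup. It
follows that $X_P^H\ne\emptyset$ exactly when $H\subset\P(k)$ and $H$ has finite
image in $\P/\N_\P$. The last condition means that $U\subset\N_\P(k)$.

We claim that $Y_P^H$ is weakly contractible for each such $\P$. The group $H$
acts on $\oX_P$ through a finite group. Its fixed set in any closed face which
it preserves is contractible. Indeed, an equivariant collar reduces us to the
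open face. There the fixed set is the quotient of the convex set $X_P^H$ by the
geodesic action of a vector group.

Now take $H$-fixed points in \eqref{eqnAttach}. Both sides are colimits of
cofibrant diagrams indexed by the parabolic $k$-subgroups $\bQ\subsetneq\P$
which contain $H$. The terms are contractible on the left, and weakly
contractible on the right by induction on the rank. So \eqref{eqnAttach} is a
weak equivalence on fixed sets, and $Y_P^H\simeq\oX_P^H$. This proves the claim.

If $U=1$, take $\P=\G$. Otherwise $Y^H$ is the colimit of the cofibrant diagram
of the $Y_P^H$, $\P\in\mathcal P(H,U)$. It is then weakly equivalent to the
order complex of $\mathcal P(H,U)$, and Lemma~\ref{lemConvex} applies.
\end{proof}

\begin{cor}\label{corModel}
For neat $\ga$ there are homotopy equivalences $M_\ga\simeq\ga\bs\E$, under
which $f_g$ corresponds up to homotopy to translation by $g$.
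\end{cor}

\begin{proof}
A neat virtually unipotent group is unipotent. Let $\E'$ be a classifying space
for the finitely generated unipotent subgroups of $\G(k)$. By the theorem,
$\oX^{RBS}$ is $\ga$-homotopy equivalent to $\E\times\E'$. Now apply
Lemma~\ref{lemFamilies}(2). Compatibility with $f_g$ holds because equivariant
maps to a classifying space are unique up to homotopy.
\end{proof}

The advantage of $\E$ is that every subgroup of $\G(k)$ acts on it. This lets
us compare opposite parabolic subgroups through their common Levi subgroup.

\section{Towers of $S$-arithmetic groups}\label{sectTowers}

Fix a maximal $k$-split torus and a system $\Delta$ of simple $k$-roots, so that
$|\Delta|=r$. For $J\subset\Delta$, let $\P_J=\N_J\L_J$ be the standard
parabolic subgroup whose Levi subgroup $\L_J$ has simple roots $J$. Let
$\P_J^-=\N_J^-\L_J$ be its opposite. The unipotent group
\[
\mathbf Z=\bigcap_{J\ne\Delta}\N_J
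\]
is nontrivial, since it contains the root group of the highest root.

Let $\Sigma$ be a nonempty finite set of places outside $S$, and put
$\Lambda=\G(\OO_{S\cup\Sigma})$. For a $k$-subgroup $\H$ write
$\Lambda_H=\Lambda\cap\H(k)$ and $H_\Sigma=\prod_{v\in\Sigma}\H(k_v)$. We call
$\Sigma$ \emph{large} if the following hold for all $J\subset\Delta$:
\begin{enumerate}
\item[(a)] $\Lambda_{P_J}=\Lambda_{N_J}\rtimes\Lambda_{L_J}$, and likewise for
$\P_J^-$;
\item[(b)] $\Lambda_{L_J}$ is transitive on the minimal parabolic $k$-subgroups
of $\L_J$.
\end{enumerate}
Every $\Sigma$ which contains a suitable finite set is large. For (a), clear the
denominators of the projections to $\L_J$. For (b), an arithmetic subgroup of
$\L_J$ has finitely many orbits \cite[\S15]{Borel}, and it suffices that
$\Lambda_{L_J}$ contain elements of $\L_J(k)$ representing them.

\begin{defi}
A \emph{level structure} over a large set $\Sigma$ consists of a topological
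central extension $q\colon\cG\to G_\Sigma$ with finite kernel and a lift
$\Lambda\to\cG$ with dense image. We require that $q$ map the closure of
$\Lambda_N$ isomorphically onto $N_\Sigma$ for $\N=\N_\emptyset$ and
$\N=\N_\emptyset^-$. For a compact open subgroup $K\subset\cG$, let $\ga_K$ be
its inverse image in $\Lambda$. This is an $S$-arithmetic group, and it is neat
if $K$ is small.
\end{defi}

By strong approximation, $\cG=G_\Sigma$ is a level structure. As $\Sigma$ and
$K$ vary, its groups $\ga_K$ are cofinal among the $S$-congruence subgroups. To
reach the other subgroups we need covers.

\begin{lem}\label{lemLevel}
Let $r\ge2$ and let $\ga$ be $S$-arithmetic. For every $\Sigma$ containing a
suitable finite set, there are a level structure and a $K$ with
$\ga_K\subset\ga$.
\end{lem}

\begin{proof}
Let $\A^S$ be the ring of adeles outside $S$. The completion $\widehat G$ of
$\G(k)$ with respect to its $S$-arithmetic subgroups is a central extension
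$q\colon\widehat G\to\G(\A^S)$ with finite kernel $C$. Choose a compact open
subgroup $\widehat U$ with $\widehat U\cap C=1$ and
$\widehat U\cap\G(k)\subset\ga$. Unipotent groups have the congruence subgroup
property. So for $\N=\N_\emptyset$ or $\N_\emptyset^-$, the closure of $\N(k)$ is
the image of a continuous section $\sigma$ over $\N(\A^S)$.

Put $K^\Sigma=\prod_{v\notin S\cup\Sigma}\G(\OO_v)$, where $\OO_v$ is the ring of
integers of $k_v$. Take $\Sigma$ so big that $K^\Sigma\subset q(\widehat U)$ and
$\sigma(\N(\A^S)\cap K^\Sigma)\subset\widehat U$ for both groups $\N$. Let
$\cG=q^{-1}(G_\Sigma)$ and $\mathcal K=\widehat U\cap q^{-1}(K^\Sigma)$.
Commutators define a bimultiplicative map $G_\Sigma\times K^\Sigma\to C$, which
is trivial because $G_\Sigma$ is perfect. Hence
$q^{-1}(G_\Sigma\times K^\Sigma)=\cG\times\mathcal K$, and $\Lambda$ is dense in
this open subgroup. Project $\Lambda$ to $\cG$. The closure of the image of
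$\Lambda_N$ is $\sigma(N_\Sigma)$, so we have a level structure. Take
$K=\widehat U\cap\cG$.
\end{proof}

Given a level structure, write $\widetilde\Omega=q^{-1}(\Omega)$ for
$\Omega\subset G_\Sigma$. For a $k$-subgroup $\N$ of $\N_\emptyset$ or
$\N_\emptyset^-$, let $\overline N$ be the closure of $\Lambda_N$ in $\cG$. By
strong approximation it maps isomorphically onto $N_\Sigma$. Since $N_\Sigma$ is
divisible, $\overline N$ is the set of $|\ker q|$-th powers in
$\widetilde N_\Sigma=\overline N\times\ker q$. Therefore \emph{every element of
$\cG$ whose image normalizes $N_\Sigma$ normalizes $\overline N$}.

\section{The homotopy groups of the compactifications}

From now on $r\ge2$. We state the main theorem here and derive its
consequences. Its proof is given in \S\ref{sectProof}.

Let $\tau_jY$ denote the $j$-th Postnikov stage of $Y$. Two maps from a CW
complex to $Y$ are homotopic on the $j$-skeleton if and only if they are
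homotopic as maps to $\tau_jY$. So this condition does not depend on the cell
structure, and it is preserved by composition.

\begin{thm}\label{thmMain}
\begin{enumerate}
\item For every $S$-arithmetic subgroup $\ga$ and every $g\in\G(k)$, there is a
subgroup $\ga'$ of finite index in $\ga\cap g^{-1}\ga g$ such that
$f_1,f_g\colon M_{\ga'}\to M_\ga$ are homotopic on the $(r-1)$-skeleton.
\item Let $\Sigma$ be large, let $A$ be any abelian group, and let $i<r$. Then
$\Lambda$ acts trivially on $\varinjlim_KH^i(M_{\ga_K};A)$, where $K$ runs over
the compact open subgroups of $G_\Sigma$.
\end{enumerate}
\end{thm}

\begin{cor}\label{corCentral}
For every $S$-congruence subgroup $\ga$ and every $g\in\G(k)$, there is an
$S$-congruence subgroup $\ga'\subset\ga\cap g^{-1}\ga g$ such that $f_1$ and
$f_g$ induce the same map $\pi_i(M_{\ga'})\to\pi_i(M_\ga)$ for all $i<r$. In
particular, $\G(k)$ acts trivially on $C_i(S,\G)$ for $i<r$.
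\end{cor}

\begin{proof}
For $i=1$ we have an inverse system of finite groups whose limit is the
congruence subgroup kernel. The assertion is then its centrality.

Let $i\ge2$. We may assume $\ga$ is neat, so that $M_{E\ga}$ is the universal
cover of $M_\ga$. Apply Theorem~\ref{thmMain}(1) to $E\ga$, and call the
resulting subgroup $\ga''$. It suffices to find an $S$-congruence subgroup
$\ga'\subset\ga\cap g^{-1}\ga g$ with $E\ga'\subset\ga''$. The group $\ga''$
contains a normal subgroup of $\G(\OO_S)$ of some finite index $m$. If $u$ is
unipotent and $u\equiv1\pmod{d!\,m^d}$, the binomial series shows that
$u^{1/m}\in\G(\OO_S)$. Thus $u\in\ga''$, and any sufficiently deep principal
congruence subgroup will do.
\end{proof}

\begin{cor}\label{corRational}
For every $S$-arithmetic subgroup $\ga$ and $2\le i<r$, the group
$\pi_i(M_\ga)$ is finitely generated and has the same rank as $\pi_i(X_u)$.
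\end{cor}

For instance, let $\ga$ have finite index in $\SL_n(\Z)$ and let
$2\le i\le n-2$. Then $\pi_i(M_\ga)$ has rank one for $i=5,9,13,\dots$ and is
finite otherwise.

\begin{proof}
Homology has rational coefficients in this proof. Call a map \emph{good} if it
is bijective on $H_i$ for $i<r$ and surjective on $H_r$. By transfer,
$H^*(M_\ga)$ is the space of $\ga$-invariants in the direct limit over all
$S$-arithmetic subgroups. So Theorem~\ref{thmMain}(1) shows that all the maps
$f_1$ are good. Transfer and Corollary~\ref{corModel} give
$H_*(M_\ga)=H_*(\ga\bs\E)$ for all $\ga$.

The group $\Lambda$ acts on the product $X_\Sigma$ of the Bruhat-Tits buildings
at $\Sigma$. A closed chamber is a strict fundamental domain, and the
stabilizers $\ga_\sigma$ of its faces are $S$-arithmetic.
Lemma~\ref{lemFamilies}(2), with $Y=X_\Sigma$, gives a spectral sequence
\[
E^1_{a,b}=\bigoplus_{\dim\sigma=a}H_b(\ga_\sigma\bs\E)\Longrightarrow
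H_{a+b}(\Lambda\bs\E).
\]
For $b<r$ the coefficient system on the chamber is constant. Hence
$\ga\bs\E\to\Lambda\bs\E$ is good whenever $\ga\subset\Lambda$. Letting $\Sigma$
grow, we find that $\ga\bs\E\to\G(k)\bs\E$ is good. The target is simply
connected, since $\G(k)$ is generated by unipotent elements.

We next show, by induction on $I\subset\Delta$, that
$B\L_I(k)\to\L_I(k)\bs\E$ is a homology isomorphism. For $I=\emptyset$ the
action on $\E$ is free. In general, compare the homotopy quotient and the
ordinary quotient of the pair in Lemma~\ref{lemFreeCells}. Their relative
homology groups agree, because the cells are free. Filtering the building by
skeleta, we are reduced to the same assertion for the groups
$\bQ=\P_J\cap\L_I$ with $J\subsetneq I$. By Lemma~\ref{lemFamilies}(1),
$\bQ(k)\bs\E\simeq\L_J(k)\bs\E$. Also $H_*(\bQ(k))=H_*(\L_J(k))$. To see this,
evaluate at $2$ a central cocharacter of $\L_J$ which defines $\bQ$. The
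resulting central element acts on $H_b(\N_\bQ(k))$, $b>0$, without the
eigenvalue $1$. This completes the induction.

By the theorem of Borel and Yang \cite{BY}, the algebra of invariant forms on
$X_\infty$ maps isomorphically onto $H^*(\G(k);\R)$. This algebra, with zero
differential, is therefore a real model of $\G(k)\bs\E$. It is also a real
model of $X_u$. So the homotopy groups of these two spaces have the same ranks.

Finally choose a neat $\ga'\subset\ga_{fix}$ with $M_{\ga'}$ simply connected.
The maps $M_{\ga_{fix}}\leftarrow M_{\ga'}\to\G(k)\bs\E$ are good maps of simply
connected spaces. They are therefore bijective on $\pi_i\otimes\Q$ for $i<r$.
The homotopy groups of $M_{\ga_{fix}}$ are finitely generated by
Theorem~\ref{thmType} and Serre's theorem.
\end{proof}

Now let $S=S_\infty$. Fix a prime $p$ and a compact open subgroup $K^p$ of the
group of finite adelic points of $\G$ away from $p$. The completed cohomology
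of tame level $K^p$ is
\[
\widetilde H^i(K^p)=\varinjlim_{K_p}H^i(\G(k)\cap K_pK^p;\F_p),
\]
where $K_p$ runs over the compact open subgroups of $\G(k\otimes\Q_p)$. Let
$K_p(m)$ be the principal congruence subgroup of level $p^m$, and put
$\ga(p^m)=\G(k)\cap K_p(m)K^p$.

\begin{cor}\label{corCompleted}
For $i<r$, the group $\widetilde H^i(K^p)$ is finite and $\G(k\otimes\Q_p)$ acts
trivially on it. The dimension of $H^i(\ga(p^m);\F_p)$ is bounded independently
of $m$.
\end{cor}

\begin{proof}
Choose a large $\Sigma$ which contains the places above $p$ and for which
$K^p=K'\times K^\Sigma$. Put $H^i_\Sigma=\varinjlim_KH^i(\ga_K;\F_p)$, with
$K\subset G_\Sigma$. We first show that
\begin{equation}\label{eqnVB}
\varinjlim_KH^i(M_{\ga_K};\F_p)\cong H^i_\Sigma\qquad\text{for all }i .
\end{equation}
Let $K$ run over the open normal subgroups of a small compact open subgroup.
The fibers of the map of compact spaces
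\[
\varprojlim\ga_K\bs\oX_\infty^{BS}\longrightarrow\varprojlim M_{\ga_K}
\]
are inverse limits of nilmanifolds, with fundamental groups conjugate to the
groups $\ga_K\cap\N_\P(k)$ for a fixed $\P$. The mod $p$ cohomology of these
groups in positive degrees dies in the direct limit. For a vector group this
holds because the lattices become divisible by $p$, and the general case
follows using a central series. The Vietoris-Begle theorem and the continuity
of \v Cech cohomology give \eqref{eqnVB}.

The isomorphism is $\Lambda$-equivariant, and $\Lambda$ is dense in $G_\Sigma$.
By Theorem~\ref{thmMain}(2), the smooth representation $H^i_\Sigma$ of
$G_\Sigma$ is trivial for $i<r$.

Consider the Hochschild-Serre spectral sequence
$H^a(K;H^b_\Sigma)\Rightarrow H^{a+b}(\ga_K;\F_p)$. Its abutment and the
continuous cohomology groups $H^a(K;\F_p)$ are finite in each degree
\cite{Lazard}. By induction on $b<r$, the group $H^b_\Sigma=E_2^{0,b}$ is
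finite. The spectral sequence
$H^a(K';H^b_\Sigma)\Rightarrow\widetilde H^{a+b}(K^p)$ then shows that
$\widetilde H^i(K^p)$ is finite for $i<r$. The action on it is trivial, because
$\G(k\otimes\Q_p)$ has no proper subgroup of finite index.

For large $m$ the group $K_p(m)$ is uniform, so $\dim H^a(K_p(m);\F_p)$ is
independent of $m$ \cite{Lazard}. The last assertion follows from
$H^a(K_p(m);\widetilde H^b(K^p))\Rightarrow H^{a+b}(\ga(p^m);\F_p)$.
\end{proof}

\section{Proof of the main theorem}\label{sectProof}

The group $\mathbf Z(k)$ acts trivially on the part of the boundary which comes
from the \emph{standard} parabolic subgroups. We will show that, in the limit,
the cohomology relative to this small part vanishes below degree $r$
(Proposition~\ref{propLevi}). Obstruction theory and the simplicity of $\G(k)$
then give the theorem.

Relative to the \emph{whole} boundary, the vanishing follows from the
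Solomon-Tits theorem. To pass to the standard part we remove the other chambers
of the building at $\Sigma$, in order of their distance from the standard
chamber. By induction on the rank this loses at most one degree. We recover
that degree by showing that a class which survives is detected on finitely many
chambers. Finitely many chambers have a common opposite chamber, and this forces
the class to vanish.

\subsection{Cochain complexes}

Fix a level structure and an abelian group $A$. Let $\H$ be a $k$-subgroup of
$\G$, and let $\Omega\subset G_\Sigma$ be closed with $H_\Sigma\Omega=\Omega$.
Put
\[
C(\H,\Omega)=\varinjlim_K\Hom_{\Lambda_H}\bigl(C_*(\E),
\Map(\widetilde\Omega K/K,A)\bigr),\qquad C(\H)=C(\H,H_\Sigma).
\]
The term indexed by $K$ is the cellular cochain complex of
$\Lambda_H\bs(\E\times\widetilde\Omega K/K)$. There are restriction maps for
$\H'\subset\H$ and $\Omega'\subset\Omega$. They are surjective when $\H'=\H$,
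by extension by zero. Right translation by $g\in\cG$ gives isomorphisms
$C(\H,\Omega)\cong C(\H,\Omega q(g))$ which commute with restriction.

Suppose given complexes $C_J$ for $J\subset I$, with compatible maps
$C_J\to C_{J'}$ for $J'\subset J$. We write $\Tot_{J\subset I}C_J$ for the total
complex, in which the degrees of $C_J$ are raised by $|I|-|J|$. Set
\[
\M_I=\Tot_{J\subset I}C(\L_J).
\]

\begin{prop}\label{propLevi}
For every $I\subset\Delta$, we have $H^i(\M_I)=0$ for $i<|I|$.
\end{prop}

We prove this by induction on $I$, the case $I=\emptyset$ being trivial. Fix
$I$ with $s=|I|\ge1$, and assume the proposition for its proper subsets. Put
$\L=\L_I$. For $J\subset I$, put $\bQ_J=\P_J\cap\L$ and
$\bQ_J^-=\P_J^-\cap\L$.

\begin{lem}\label{lemRadical}
Let $\bQ$ be $\bQ_J$ or $\bQ_J^-$. Let $\Omega\subset G_\Sigma$ be a finite set
whose elements lie in distinct cosets of $Q_\Sigma$. Then restriction
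$C(\bQ,Q_\Sigma\Omega)\to C(\L_J,L_{J,\Sigma}\Omega)$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
The cosets remain disjoint after multiplication by a small $K$. After a
translation we may therefore assume $\Omega=\{1\}$. Let $\N$ be the unipotent
radical of $\bQ$. By \S\ref{sectTowers},
$\widetilde Q_\Sigma=\overline N\rtimes\widetilde L_{J,\Sigma}$. We may compute
the direct limit with the subgroups $K_NK_L$, where $K_N=K\cap\overline N$ and
$K_L=K\cap\widetilde L_{J,\Sigma}$.

Since $\Lambda_N$ is dense in $\overline N$, the fibers of
$\widetilde Q_\Sigma/K_NK_L\to\widetilde L_{J,\Sigma}/K_L$ are
$\Lambda_N$-orbits. By condition (a), the $\Lambda_Q$-orbits in the source
correspond bijectively to the $\Lambda_{L_J}$-orbits in the target. For
$x\in\widetilde L_{J,\Sigma}$ the two stabilizers are $V\rtimes H$ and $H$,
where $V=\Lambda_N\cap xK_Nx^{-1}$ and $H=\Lambda_{L_J}\cap xK_Lx^{-1}$. So the
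map of spaces at each level is a disjoint union of maps
$H\bs\E\to(V\rtimes H)\bs\E$. Apply Lemma~\ref{lemFamilies}(1).
\end{proof}

Let $\B_J=Q_{J,\Sigma}\bs L_\Sigma$. This space is compact and totally
disconnected. Write $\B=\B_\emptyset$, let $o\in\B$ be the identity coset, and
let $p_J\colon\B\to\B_J$ be the projection. For a nonempty closed set
$Y\subset\B$, let $\Omega_J(Y)\subset L_\Sigma$ be the inverse image of
$p_J(Y)$, and put
\[
D(Y)=\Tot_{J\subset I}C(\bQ_J,\Omega_J(Y)).
\]
For a nonempty closed subset $Y'\subset Y$, let $D(Y,Y')$ be the kernel of the
surjection $D(Y)\to D(Y')$. By Lemma~\ref{lemRadical}, $D(o)$ is
quasi-isomorphic to $\M_I$.

\begin{lem}\label{lemWhole}
We have $H^i(D(\B))=0$ for $i<s$.
\end{lem}

\begin{proof}
By condition (b), $\Lambda_L$ is transitive on the simplices of each type in
the Tits building $\T$ of $\L$ over $k$. Therefore
\[
D(\B)=\varinjlim_K\Hom_{\Lambda_L}\bigl(C_*(\E\times c\T,\E\times\T),
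\Map(\widetilde L_\Sigma K/K,A)\bigr).
\]
The assertion follows from Lemma~\ref{lemFreeCells}.
\end{proof}

\subsection{The Bruhat filtration}

The following is the usual shelling of a building \cite{Bjorner}, adapted to
the product of the buildings at $\Sigma$.

\begin{lem}\label{lemShelling}
There is a bounded function $\ell\colon\B\to\Z_{\ge0}$ with these properties.
\begin{enumerate}
\item The sets $\B^n=\{\ell\le n\}$ are closed, and $\B^0=\{o\}$.
\item On each fiber of $p_J$ the function $\ell$ attains its minimum at exactly
one point. We call such points \emph{$J$-minimal}.
\item For $n\ge1$, the set $\B^n\setminus\B^{n-1}$ is a finite disjoint union of
relatively open sets $Z$. For each $Z$ there is a subset $I(Z)\subsetneq I$ such
that a point of $Z$ is $J$-minimal if and only if $J\subset I(Z)$.
\end{enumerate}
\end{lem}

\begin{proof}
For each $v\in\Sigma$ choose a minimal parabolic $k_v$-subgroup of $\L$ inside
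$\bQ_\emptyset$. Let $B$ be the product of their groups of $k_v$-points, and let
$W$ be the product of the relative Weyl groups. Then $Q_{J,\Sigma}=BW_JB$ for a
standard parabolic subgroup $W_J$ of the Coxeter group $W$. The $B$-orbits $Z_w$
in $\B$ are indexed by the elements $w$ which are shortest in $W_\emptyset w$.
On $Z_w$ let $\ell$ be the length of $w$. The closure of $Z_w$ consists of $Z_w$
and orbits of smaller length. This gives (1), and it shows that $Z_w$ is open in
its level set.

If $w$ is shortest in $W_Jw$, then
$B\cap w^{-1}Q_{J,\Sigma}w=B\cap w^{-1}Bw$. So $p_J$ is injective on $Z_w$. All
other orbits with the same image have greater length, which proves (2).

Let $I(Z_w)$ be the set of $\alpha\in I$ such that $w$ is shortest in
$W_{\{\alpha\}}w$. For nonempty $J$, the group $W_J$ is generated by the
$W_{\{\alpha\}}$ with $\alpha\in J$. Hence $w$ is shortest in $W_Jw$ exactly
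when $J\subset I(Z_w)$. For $J=I$ this forces $w=1$, and (3) follows.
\end{proof}

\begin{lem}\label{lemDetect}
We have $H^i(D(\B,o))=0$ for $i<s$. Moreover, every nonzero class in
$H^s(D(\B,o))$ has nonzero image in $H^s(D(Y,o))$ for some finite set $Y\ni o$.
\end{lem}

\begin{proof}
The complex $C(\bQ_J,L_\Sigma)$ consists of modules over the ring of locally
constant $\Z$-valued functions on $\B_J$. It is therefore the complex of global
sections of a complex of sheaves $\cS_J$ on $\B_J$. The sets $p_J(Y)K$ form a
basis of clopen neighborhoods of $p_J(Y)$. So the sections of $\cS_J$ over
$p_J(Y)$ are $C(\bQ_J,\Omega_J(Y))$.

Let $n\ge1$. By Lemma~\ref{lemShelling}, the inverse image in $\B^n$ of
$p_J(\B^n)\setminus p_J(\B^{n-1})$ is the union of the sets $Z$ in
$\B^n\setminus\B^{n-1}$ with $J\subset I(Z)$. On this union $p_J$ is injective.
It is a homeomorphism onto its image because $\B^n$ is compact. Consequently
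\begin{equation}\label{eqnGraded}
D(\B^n,\B^{n-1})=\bigoplus_Z\Gamma_c(Z,\cS_Z),
\end{equation}
where $\Gamma_c$ denotes sections with compact support. Here $\cS_Z$ is
$\Tot_{J\subset I(Z)}p_J^*\cS_J|_Z$ with degrees raised by $s-|I(Z)|$.

By right translation and Lemma~\ref{lemRadical}, each stalk of $\cS_Z$ is
quasi-isomorphic to $\M_{I(Z)}$ with the same shift. By the induction
hypothesis, the cohomology sheaves $\mathcal H^i(\cS_Z)$ vanish for $i<s$. The
functor $\Gamma_c$ is exact on a locally compact totally disconnected space. So
the cohomology of \eqref{eqnGraded} is
$\bigoplus_Z\Gamma_c(Z,\mathcal H^i(\cS_Z))$, and it vanishes for $i<s$. This
proves the first assertion.

Let $0\ne\xi\in H^s(D(\B,o))$. Take the least $n$ for which $\xi$ has nonzero
image in $H^s(D(\B^n,o))$. This image comes from a nonzero element
$\eta\in\bigoplus_Z\Gamma_c(Z,\mathcal H^s(\cS_Z))$. Choose a point $x$ at which
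the germ $\eta_x$ is nonzero.

Let $Y$ be the smallest set which contains $x$ and which contains, with each of
its points, the $J$-minimal point in the same fiber of $p_J$ for every $J$.
Each new point has smaller $\ell$ than the one it comes from. So $Y$ is finite,
$o\in Y$, and all points of $Y$ other than $x$ have $\ell<n$. Put
$Y^m=Y\cap\B^m$. By the choice of $Y$, the set $p_J(Y^m)\setminus p_J(Y^{m-1})$
is in bijection with the $J$-minimal points of $Y^m\setminus Y^{m-1}$. Thus
$D(Y^m,Y^{m-1})$ is the direct sum of the stalks of the $\cS_Z$ at the points of
$Y^m\setminus Y^{m-1}$.

It follows that $H^{s-1}(D(Y^{n-1},o))=0$. Hence
$H^s(D(Y,Y^{n-1}))\to H^s(D(Y,o))$ is injective. It sends $\eta_x$ to the image
of $\xi$, which is therefore nonzero.
\end{proof}

\subsection{Opposite chambers}

\begin{lem}\label{lemOpposite}
If $Y\subset\B$ is finite and contains $o$, then $H^*(D(Y))\to H^*(D(o))$ is
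surjective.
\end{lem}

\begin{proof}
Let $\N^-$ be the unipotent radical of $\bQ_\emptyset^-$. The big cell
$\bQ_\emptyset\N^-$ is Zariski open in $\L$, and each $\L(k_v)$ is Zariski
dense. So some right translation moves all of $Y$ into $o\cdot N^-_\Sigma$. A
further translation by an element of $N^-_\Sigma$ returns the base point to
$o$. We may thus assume that $Y=o\cdot\Omega$, where
$1\in\Omega\subset N^-_\Sigma$.

For each $J$ we have $L_{J,\Sigma}\Omega\subset Q^-_{J,\Sigma}$. Restriction
gives a commutative diagram, natural in $J$:
\[
\begin{array}{ccccc}
C(\bQ_J,Q_{J,\Sigma}\Omega)&\overset{\sim}{\longrightarrow}&
C(\L_J,L_{J,\Sigma}\Omega)&\longleftarrow&C(\bQ_J^-)\\
\downarrow&&\downarrow&&\|\\
C(\bQ_J)&\overset{\sim}{\longrightarrow}&C(\L_J)&
\overset{\sim}{\longleftarrow}&C(\bQ_J^-).
\end{array}
\]
Since $\bQ_J\cap\bQ_J^-=\L_J$, two elements of $\Omega$ lie in the same coset of
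$Q_{J,\Sigma}$ exactly when they lie in the same coset of $L_{J,\Sigma}$. So the
three marked arrows are quasi-isomorphisms by Lemma~\ref{lemRadical}.

Now take total complexes. The right square shows that the middle vertical map
is surjective on cohomology. By the left square, so is the left vertical map,
which is $D(Y)\to D(o)$.
\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{propLevi}}]
By Lemma~\ref{lemWhole}, the connecting map
\[
\delta\colon H^i(D(o))\longrightarrow H^{i+1}(D(\B,o))
\]
is injective for $i<s$. For $i<s-1$ its target vanishes by
Lemma~\ref{lemDetect}. Let $i=s-1$. For each finite $Y\ni o$, the composite of
$\delta$ with the restriction to $H^s(D(Y,o))$ is the connecting map of the pair
$(Y,o)$. This map is zero by Lemma~\ref{lemOpposite}. So $\delta=0$ by
Lemma~\ref{lemDetect}. Thus $H^i(\M_I)=H^i(D(o))=0$ for all $i<s$.
\end{proof}

\subsection{Conclusion}

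\begin{proof}[Proof of Theorem~\textup{\ref{thmMain}}]
Fix a level structure. Since $\Lambda$ is dense in $\cG$,
\[
B_K:=\Lambda\bs(\E\times\cG/K)=\ga_K\bs\E .
\]
For small $K$ this is a model of $M_{\ga_K}$, by Corollary~\ref{corModel}. If
$g\in\cG$ and $K'\subset gKg^{-1}$, right translation defines a map
$R_g\colon B_{K'}\to B_K$. For $g\in\Lambda$ it corresponds to $f_{g^{-1}}$.

For $J\ne\Delta$ put
\[
B_{J,K}=\Lambda_{P_J}\bs\bigl(\E^{\Lambda_{N_J}}\times
\widetilde P_{J,\Sigma}K/K\bigr).
\]
These spaces form a diagram indexed by the proper subsets of $\Delta$, and it
maps to $B_K$. Let $W_K$ be its homotopy colimit. By
Lemma~\ref{lemFamilies}(1) and Lemma~\ref{lemRadical}, the direct limit of the
relative cochains of $W_K\to B_K$ is quasi-isomorphic to $\M_\Delta$. Hence, for
every abelian group $A$,
\begin{equation}\label{eqnRelative}
\varinjlim_KH^i(B_K,W_K;A)=0\qquad\text{for }i<r.
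\end{equation}

Let $z$ lie in the closure $\overline Z$ of $\Lambda_Z$, and let
$K'\subset K\cap zKz^{-1}$. We claim that \emph{$R_z$ and $R_1$ agree on
$W_{K'}$}. Take $x\in\widetilde P_{J,\Sigma}$ and $e\in\E^{\Lambda_{N_J}}$. Then
$xzx^{-1}\in\overline N_J$. By density, $xzK=nxK$ for some $n\in\Lambda_{N_J}$.
Therefore
\[
[e,xzK]=[n^{-1}e,xK]=[e,xK],
\]
which proves the claim.

To prove (2), take $\cG=G_\Sigma$. By \eqref{eqnRelative}, the group
$\varinjlim H^i(B_K;A)$ injects into $\varinjlim H^i(W_K;A)$ for $i<r$. By the
claim, $Z_\Sigma$ acts trivially on it. The normal closure of $Z_\Sigma$ is
$G_\Sigma$, so (2) follows.

Assertion (1) says that $\G(k)$ acts trivially on the pro-object
$(\tau_{r-1}M_\ga)_\ga$ of the homotopy category. The kernel of this action is a
normal subgroup of $\G(k)$. It therefore suffices to treat one noncentral
element, and we choose $z^{-1}$ for some $1\ne z\in\mathbf Z(k)$.

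After shrinking $\ga$, we may assume that it is neat and that $M=\ga\bs\E$ is
simply connected. By Lemma~\ref{lemLevel} there is a level structure with
$z\in\Lambda$ and $\ga_K\subset\ga$. Composing $R_1$ and $R_z$ with $B_K\to M$,
we get two maps $B_{K'}\to M$ which agree on $W_{K'}$.

We show by induction on $i<r$ that, for $K'$ small enough, the two induced maps
to $\tau_iM$ are homotopic relative to $W_{K'}$. This is clear for $i=1$. For
$i\ge2$, the map $\tau_iM\to\tau_{i-1}M$ is a principal fibration. The
obstruction to lifting a given relative homotopy lies in
$H^i(B_{K'},W_{K'};\pi_i(M))$, and it is natural in $K'$. By
\eqref{eqnRelative} it vanishes after we shrink $K'$. The case $i=r-1$ gives
(1), with $\ga'=\ga_{K'}$.
\end{proof}

\section{Appendix}

\subsection{The range is sharp}

\begin{prop}
Let $k=\Q$, $S=\{\infty\}$ and $\G=\SL_n$ with $n\ge3$, so that $r=n-1$. Then
$\G(\Q)$ acts nontrivially on the inverse system of the groups $\pi_r(M_\ga)$.
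In particular, Theorem~\ref{thmMain}\textup{(1)} fails for the $r$-skeleton.
\end{prop}

\begin{proof}
Avramidi and Nguyen-Phan \cite{AN} proved that, for a suitable prime $p$, the
dimension of $H_{n-1}(\SL_n(\Z,p^m);\Q)$ is unbounded as $m\to\infty$. Suppose
that the action in the proposition is trivial. Here all arithmetic subgroups
are congruence subgroups. For simply connected $M_\ga$ there is an exact
sequence
\[
0\to H^r(\tau_{r-1}M_\ga;\F_p)\to H^r(M_\ga;\F_p)\to\Hom(\pi_r(M_\ga),\F_p).
\]
In the direct limit, $\G(\Q)$ acts trivially on the outer terms. Since it is
perfect, it acts trivially on the middle term too.

By \eqref{eqnVB} and strong approximation, the finite adelic group then acts
trivially on $\varinjlim_\ga H^b(\ga;\F_p)$ for $b\le r$. The Hochschild-Serre
spectral sequence for $K^\Sigma$ shows that the perfect group $G_\Sigma$ acts
unipotently, hence trivially, on $H^b_\Sigma$ for $b\le r$. The proof of
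Corollary~\ref{corCompleted} now applies in degree $r$. It bounds
$\dim H^r(\SL_n(\Z,p^m);\F_p)$ independently of $m$, which is a contradiction.
\end{proof}

\subsection{Satake compactifications}

The fundamental group of a Satake compactification is a quotient of
$\pi_1(M_\ga)$ \cite{JMSS}. There is no such control in higher degrees, however
large the rank.

\begin{prop}
Let $n\ge4$ and $\ga=\SL_n(\Z,m)$ with $m\ge3$. Let
$Y={}_\Q\oX_\infty^{\tau}$, where $\tau$ has highest weight twice the second
fundamental weight. Then $\dim H^2(\ga\bs Y;\Q)$ is at least twice the genus of
the modular curve $X(m)$. In particular, the rank of $\pi_2(\ga\bs Y)$ is
unbounded as $m\to\infty$.
\end{prop}

\begin{proof}
The strata of $Y$ are of two kinds. There is a point for each plane in $\Q^n$.
There is also a copy of the symmetric space of $\SL(V''/V')$ for each pair
$V'\subset V''\subset\Q^n$ with $\dim V'\le1$ and $\dim V''\ge3$.

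Let $x$ be the point attached to the standard plane $V$, and let $\P$ be the
stabilizer of $V$. The union of $x$ and the strata with $V'\subset V\subset V''$
is open. Indeed, its inverse image in $\oX_\infty^{BS}$ is the union of the
corners of the parabolic subgroups of $\P$. The action of $\ga$ on $Y$ is
discontinuous \cite{JMSS}. So this open set contains a $\ga_x$-stable
neighborhood $O$ of $x$ which is disjoint from its translates by
$\ga\setminus\ga_x$.

Let $y\in O\setminus\{x\}$. Then $\ga_y\subset\ga_x$. By neatness, $\ga_y$ acts
trivially on $V'$ and on $V''/V'$, and hence unipotently on $V$.

Restriction to $V$ maps $\ga_x$ onto $\SL_2(\Z,m)$. So each class in
$H^1(X(m);\Q)$ gives a homomorphism $\chi\colon\ga_x\to\Q$ which vanishes on all
these groups $\ga_y$. Let $\rho\colon\ga\bs\oX_\infty^{BS}\to\ga\bs Y$ be the
projection, which is proper. Then $\chi$ defines a section of $R^1\rho_*\Q$ over
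$\ga_x\bs O$ whose germs vanish away from $x$. Its germ at $x$ is nonzero if
$\chi\ne0$, because the fiber of $\rho$ is $\ga_x\bs\overline{e(P)}$ and
$\overline{e(P)}$ is connected. Extension by zero thus embeds $H^1(X(m);\Q)$ in
the middle term of the exact sequence
\[
H^1(\ga;\Q)\longrightarrow H^0(\ga\bs Y;R^1\rho_*\Q)\longrightarrow
H^2(\ga\bs Y;\Q).
\]
The first term vanishes since $n\ge3$, which proves the first assertion. The
second follows from Hopf's theorem, because $\pi_1(\ga\bs Y)$ is finite.
\end{proof}

\subsection{The $S$-rank}\label{ssectSrank}

We do not know whether Theorem~\ref{thmMain} holds with $r$ replaced by the
$S$-rank. Our argument obtains its range from the Tits building over $k$, which
does not see the additional rank.

For $\SL_2$ over a field with $r_1$ real and $r_2$ complex places, the stronger
statement would make mod $p$ completed cohomology finite in all degrees below
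$r_1+r_2$. This is closely tied to the vanishing conjecture of Calegari and
Geraghty \cite{CG}, which to our knowledge is open for general $k$. For totally
real $k$, completed cohomology in this range is studied by Pan \cite{Pan}.

\end{document}
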